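\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\cD}{\mathcal D}
\newcommand{\cT}{\mathcal T}

\begin{document}

\title[Persistent rotation for defocusing waves]
{Local decay estimates and persistent rotation for the defocusing energy critical wave equation with a potential}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We ask whether every finite energy solution of $\Box u+Vu+u^5=0$ in $\R^{1+3}$ splits, for large times, into a steady state and a free wave. For radial data and generic radial potentials this is a theorem of Jia, Liu and Xu. We show that it fails for nonradial data, for every smooth, compactly supported, axially symmetric potential with a bound state which is not axially symmetric.

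The counterexamples include smooth compactly supported data, and they are stable within a symmetry class. The solution approaches a circle of steady states and travels around it forever, through an angle asymptotic to an explicit multiple of $t^{1/2}$. The proof rests on a local decay estimate modulo a zero mode.
\end{abstract}

\maketitle

\section{Introduction}

This article takes up the final state problem studied by Jia, Liu, Schlag and Xu \cite{JLX,JLSX1,JLSX2}, using an estimate modulo a zero mode, in the spirit of those which Marzuola, Metcalfe and Tataru \cite{MMT} proved for linear Schr\"odinger evolutions with a zero resonance.

For a real, decaying potential $V$ in $\R^3$ we consider real solutions of
\begin{equation}\label{eq}
\Box u+V(x)u+u^5=0,\qquad \Box=\partial_t^2-\Delta .
\end{equation}
We write $\vec u=(u,\partial_tu)$. Data in $\dot H^1\times L^2$ give rise to a unique global solution which is locally in time in $L^5_tL^{10}_x$; see \cite{JLX}, where the sign of $V$ is reversed. One says that $u$ \emph{scatters to a steady state} if there are a time independent solution $Q\in\dot H^1$ and a finite energy free wave $u_L$ with
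\begin{equation}\label{scatter}
\lim_{t\to\infty}\|\vec u(t)-(Q,0)-\vec u_L(t)\|_{\dot H^1\times L^2}=0 .
\end{equation}
The question is whether every solution does so.

For radial potentials and radial data, it is proved in \cite{JLX} that $\vec u-\vec u_L$ approaches the set of steady states, and that \eqref{scatter} holds for generic $V$. The authors raise the possibility that a solution might stay near a continuum of steady states without converging, should some exotic potential admit one. The sets of data which scatter to a given hyperbolic steady state are described in \cite{JLSX1}, and without symmetry in \cite{JLSX2}. The latter paper states the expectation that \eqref{scatter} holds generically, and leaves the nonradial behavior open.

For the focusing equation without potential, resolution into solitons was proved for radial solutions in \cite{DKM}, and along a sequence of times in \cite{DJKM}. The results closest to ours are the recent counterexamples of Chen, Holmer and Shen \cite{CHS3,CHS5} to resolution with fixed profiles for that equation, in dimensions three and five. There the core of a specially constructed solution is displaced along a conformal family by impulses from incoming radiation.

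We show that \eqref{scatter} fails for \eqref{eq}, and that neither an exotic potential nor incoming radiation is needed. A nonsymmetric steady state which is set spinning is braked by its own radiation, but too weakly for the angle to converge. To our knowledge these are the first solutions of \eqref{eq} which do not scatter to a steady state. By contrast, frictional damping on a bounded domain forces convergence when the nonlinearity is analytic and subcritical \cite{HJ}.

\subsection{Steady states}
Our assumptions on the potential are
\begin{itemize}
\item[(V1)] $V\in C_0^\infty(\R^3)$ is a real function of $x_1^2+x_2^2$ and $x_3$;
\item[(V2)] $-\Delta+V$ has a negative eigenvalue with an eigenfunction which is not invariant under rotations about the $x_3$ axis.
\end{itemize}
If $V$ satisfies (V1) and is negative somewhere, then all large multiples of $V$ satisfy (V2). For radial $V$, (V2) asks for a bound state of angular momentum one.

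Let $R_\theta$ be the rotation by $\theta$ about the $x_3$ axis, and set
\[
f_\theta=f\circ R_\theta,\qquad f'=\frac{d}{d\theta}f_\theta\Big|_{\theta=0}=x_1\partial_2f-x_2\partial_1f,\qquad \la f,g\ra=\int fg\,dx .
\]
We call $f$ \emph{antisymmetric} if $f_\pi=-f$. The flow of \eqref{eq} preserves this class.

\begin{proposition}\label{prop.state}
Assume (V1) and (V2). There is a smooth steady state $\phi$ which is odd in $x_1$, even in $x_2$, positive for $x_1>0$, and has the following properties.

(i) $|\partial^\alpha\phi|\lesssim_\alpha\la x\ra^{-2-|\alpha|}$, and for some $d>0$,
\[
\phi(x)=\frac{d\,x_1}{4\pi|x|^3}+O(|x|^{-3}).
\]

(ii) Let $\psi=\phi'$ and $W=V+5\phi^4$. For antisymmetric $z\in\dot H^1$,
\[
\int|\nabla z|^2+W|z|^2\,dx\ge0,
\]
with equality only for multiples of $\psi$.
\end{proposition}

We fix such a $\phi$. It has dipole moment $d$, and we set
\[
I=\|\psi\|_{L^2}^2,\qquad \gamma=\frac{d^2}{12\pi I}.
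\]

\subsection{Rotating solutions}
Let $\cD\subset\dot H^1\times L^2$ be the space of real antisymmetric pairs in $C^2\times C^1$ with finite norm
\[
\|(u_0,u_1)\|_\cD=\sum_{|\alpha|\le2}\|\la x\ra^{\frac9{10}+|\alpha|}\partial^\alpha u_0\|_{L^\infty}
+\sum_{|\alpha|\le1}\|\la x\ra^{\frac{19}{10}+|\alpha|}\partial^\alpha u_1\|_{L^\infty}.
\]

\begin{theorem}\label{thm.main}
Assume (V1) and (V2). For each $\Lambda>0$ there are $\omega_*,C>0$ with the following property. Let $(u_0,u_1)\in\cD$ and $\omega_0=I^{-1}\la u_1,\psi\ra$ satisfy
\[
0<\omega_0\le\omega_*,\qquad \|(u_0,u_1)\|_\cD\le\Lambda\omega_0,
\]
and let $u$ solve \eqref{eq} with $\vec u(0)=(\phi+u_0,u_1)$. Then there are a function $\theta\in C^2[0,\infty)$ and a finite energy free wave $u_L$ so that
\begin{equation}\label{resolution}
\lim_{t\to\infty}\|\vec u(t)-(\phi_{\theta(t)},0)-\vec u_L(t)\|_{\dot H^1\times L^2}=0,
\end{equation}
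and, with $\mu(t)=(\omega_0^{-2}+2\gamma t)^{-1/2}$,
\begin{equation}\label{law}
|\dot\theta(t)-\mu(t)|\le C\mu(t)^{6/5},\qquad t\ge\omega_0^{-1/4}.
\end{equation}
In particular $\theta(t)\sim(2t/\gamma)^{1/2}$. The weak limit points of $u(t)$ form the whole circle $\{\phi_\theta:\theta\in\R\}$, and $u$ does not scatter to a steady state.
\end{theorem}

The reflection $x_2\to-x_2$ gives the same result for $\omega_0<0$, with the opposite sense of rotation. Thus, near $\phi$, perpetual rotation occurs in every direction of $\cD$ outside one hyperplane.

\begin{corollary}\label{cor}
Assume (V1) and (V2).

a) If $(u_0,u_1)\in\cD$ and $\la u_1,\psi\ra\ne0$, then for all small $\varepsilon\ne0$ the solution with data $(\phi+\varepsilon u_0,\varepsilon u_1)$ does not scatter to a steady state.

b) The data whose solutions do not scatter to a steady state contain an open subset of $\cD$ which meets $C_0^\infty\times C_0^\infty$.
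\end{corollary}

The function $\mu$ solves $I\dot\mu=-d^2\mu^3/(12\pi)$. This is Larmor's law for a rotating dipole, familiar from the spin-down of pulsars \cite{OG}. Radiation reaction has been derived rigorously for particles coupled to fields, see \cite{KS}, and for internal modes of Klein--Gordon equations in \cite{SW}.

Two comments on the hypotheses are in order.

\subsubsection{Shallow wells}
Condition (V2) is exactly what makes rotation possible: if (V1) holds and (V2) fails, then every steady state $Q$ is axially symmetric. Indeed, let $\tilde Q$ be the reflection of $Q$ in a plane through the axis, and let $z=Q-\tilde Q$. Then
\[
\int|\nabla z|^2+Vz^2\,dx+\int(Q^5-\tilde Q^5)(Q-\tilde Q)\,dx=0 .
\]
The first integral is nonnegative because $z$ has zero angular average. Hence $z=0$.

\subsubsection{The role of symmetry}
Since $\psi$ changes sign, $\phi$ is linearly unstable outside the antisymmetric class, and we make no claim about such data. Our result does not concern radial data. It is also compatible with \eqref{scatter} holding for generic potentials without symmetry.

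\subsection{Estimates modulo the zero mode}
In the resonant case of \cite{MMT}, the solution is measured modulo the zero energy state, which is removed by means of a local average. A uniform resolvent bound is obtained by excluding outgoing solutions, and a global parametrix then converts the local bound into space-time estimates. We likewise work modulo a zero energy state, here $\psi$.

Fix a radial $\eta\in C_0^\infty(\{|x|<1\})$ with $\eta\ge0$ and $\la\phi,x_1\eta\ra=1$. Set
\[
\chi=-x_2\eta,\qquad \Pi z=z-\la z,\chi\ra\psi .
\]
Then $\la\psi,\chi\ra=1$, so $\Pi$ is a projection with kernel spanned by $\psi$. Let $Y$ be the space of antisymmetric functions with norm $\|\la x\ra^{-5}z\|_{L^2}$, and let $E$ be the forward inverse of $\Box$.

\begin{theorem}\label{thm.lin}
Let $z,h\in L^2((-\infty,t_0];Y)$ vanish for $t<0$ and satisfy $z+E(Wz)=h$. Then, uniformly in $t_0$,
\begin{equation}\label{lin}
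\|\Pi z\|_{L^2([t_0-1,t_0];Y)}\lesssim\sum_{j\ge0}\la j\ra^{-2}\|h\|_{L^2([t_0-j-1,t_0-j];Y)} .
\end{equation}
\end{theorem}

No such bound holds for $z$ itself, because $t\psi$ solves the linearized equation. The threshold analysis behind \eqref{lin} is of the type introduced in \cite{JK}. Related convolution bounds for waves, in the absence of zero modes, are in \cite{BG}.

To prove Theorem~\ref{thm.main} we write $u=\phi_{\theta(t)}+v+w$, with $v$ a free wave and $\theta$ determined by a local average. From \eqref{lin} and weighted pointwise bounds in the style of John \cite{John} we get $w=O(\dot\theta^2)$ after a transient. This is as large as the centrifugal force, and larger than the torque $\dot\theta^3$ which we need to compute. However, in the angular momentum balance the terms linear in $w$ are time derivatives up to errors of size $\dot\theta^4$.

Section~\ref{sec.not} collects notations and bounds for retarded potentials. Proposition~\ref{prop.state} is proved in Section~\ref{sec.state}, and Theorem~\ref{thm.lin} in Section~\ref{sec.lin}. Section~\ref{sec.pt} contains the pointwise estimates for $w$. In the last section we derive the spin-down law and complete the proofs.

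\section{Notations and the retarded setup}\label{sec.not}

\subsection{Notations}
We write $r=|x|$, $\rho=|x-y|$ and $t_+=\max(t,0)$. A prime is always an angular derivative, and a dot is a time derivative. Implicit constants may depend on $V,\phi,\eta,\Lambda$, but never on $\omega_0\le1$. Antisymmetric functions have integral zero and vanish on the $x_3$ axis.

The source of the steady state is
\[
\sigma=-\Delta\phi=-V\phi-\phi^5,\qquad\text{so that}\qquad \sigma'=-\Delta\psi=-W\psi .
\]
By Proposition~\ref{prop.state}, the functions $\phi$, $W$, $\sigma$ and all their angular derivatives are $O(\la r\ra^{-2})$, $O(\la r\ra^{-8})$, $O(\la r\ra^{-10})$ respectively.

We use the nonincreasing weights
\[
\mu(t)=(\omega_0^{-2}+2\gamma t_+)^{-\frac12},\qquad \nu(t)=\mu(t)^2+\omega_0\la t_+\ra^{-\frac74}.
\]
They satisfy
\begin{equation}\label{w1}
\omega_0\la t_+\ra^{-\frac12}\lesssim\mu\lesssim\min(\omega_0,\la t_+\ra^{-\frac12}),\qquad \mu^2\le\nu\lesssim\mu,
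\end{equation}
\begin{equation}\label{w2}
\mu(t-\tau)\lesssim\la\tau\ra^{\frac12}\mu(t),\qquad \nu(t-\tau)\lesssim\la\tau\ra^{\frac74}\nu(t),\qquad\tau\ge0,
\end{equation}
and
\begin{equation}\label{w3}
\sum_{0\le j\le t}\la j\ra^{-\frac74}\nu(t-j)\lesssim\nu(t),\qquad t\ge0 .
\end{equation}
To see \eqref{w3}, note that $\nu(t-j)\lesssim\nu(t)$ for $j\le t/2$. For $j>t/2$ the second term of $\nu$ contributes $O(\omega_0\la t\ra^{-7/4})$. The first term contributes $O(\omega_0^2)$, and also $O(\la t\ra^{-7/4}\log(2+t))$, hence $O(\mu^2)$.

\subsection{Retarded potentials}
Let $E_0=(-\Delta)^{-1}$, and
\begin{align*}
Eg(t,x)&=\frac1{4\pi}\int\frac{g(t-\rho,y)}{\rho}\,dy,\\
E_1g(t,x)&=-\frac1{4\pi}\int\frac1\rho\int_0^\rho g(t-\tau,y)\,d\tau\,dy,\\
E_2g(t,x)&=\frac1{4\pi}\int\!\!\int_0^\rho\Big(1-\frac\tau\rho\Big)g(t-\tau,y)\,d\tau\,dy .
\end{align*}
If $g$ is antisymmetric then $\int g\,dy=0$, and differentiation gives
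\begin{equation}\label{E12}
\partial_tE_2g=E_1g,\qquad \partial_tE_1g=(E-E_0)g .
\end{equation}
Suppose also that $g=0$ for $t<0$, and let $F$ be the forward solution of $\ddot F=g$. Then $E_2g=(E-E_0)F$, and therefore
\begin{equation}\label{E2box}
\Box E_2g=-E_0g .
\end{equation}

\begin{lemma}\label{lem.ret}
a) Let $g=0$ for $t<0$ and $|g|\le\nu(t+r)\la r\ra^{-7/2}$. Then
\begin{equation}\label{ret1}
|Eg|\lesssim\nu(t-r)\la r\ra^{-1},
\end{equation}
and for antisymmetric $\zeta$ with $|\zeta|\le\la r\ra^{-10}$,
\begin{equation}\label{ret2}
|\la\zeta,E_1g(t)\ra|+|\la\zeta,E_2g(t)\ra|\lesssim\nu(t).
\end{equation}

b) Let $g$ be antisymmetric. With suprema taken over $t-r-|y|\le s\le t$,
\begin{align}
|E_1g(t,x)|&\lesssim\la r\ra^{-1}\int\la y\ra\sup_s|g(s,y)|\,dy,\label{ret3}\\
|E_2g(t,x)|&\lesssim\int\la y\ra\sup_s\|g(\cdot,y)\|_{L^1[s-1,s]}\,dy .\label{ret4}
\end{align}
\end{lemma}

\begin{proof}
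For $0<\rho_1\le\rho_2$ and $\tau\ge0$ we have
\begin{equation}\label{kern}
\begin{gathered}
\Big|\Big(1-\frac\tau{\rho_2}\Big)_+-\Big(1-\frac\tau{\rho_1}\Big)_+\Big|\le\frac{\rho_2-\rho_1}{\rho_2}1_{\tau\le\rho_2},\\
\big\|\rho_2^{-1}1_{[0,\rho_2]}-\rho_1^{-1}1_{[0,\rho_1]}\big\|_{L^1}=2\,\frac{\rho_2-\rho_1}{\rho_2}.
\end{gathered}
\end{equation}
In b) we may subtract from each kernel its value at $\rho=r$, since $g$ has integral zero. Then \eqref{kern} applies with $\rho_2-\rho_1\le|y|$ and $r\le\rho_2\le r+|y|$, and gives both bounds.

In a), if $\tau\le r+|y|$ then $|g(t-\tau,y)|\le\nu(t-r)\la y\ra^{-7/2}$. This gives \eqref{ret1} and $|E_1g|\lesssim\nu(t-r)$. For $E_2$ we use $\int\zeta=0$ to subtract the value of the kernel at $\rho=|y|$. Now $\rho_2-\rho_1\le r$, so
\[
|\la\zeta,E_2g(t)\ra|\lesssim\int|\zeta|\,r\,\nu(t-r)\,dx .
\]
We conclude by \eqref{w2}.
\end{proof}

\subsection{Free waves}
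\begin{lemma}\label{lem.free}
Let $v$ be the free wave with data $(v_0,v_1)\in\cD$. For $t\ge0$,
\begin{equation}\label{free1}
|v|\lesssim\|(v_0,v_1)\|_\cD\min\big(\la t+r\ra^{-\frac9{10}},\ \la r\ra\la t+r\ra^{-\frac{19}{10}}\big).
\end{equation}
Moreover,
\begin{equation}\label{free2}
\int_0^\infty\la\sigma',v(t)\ra\,dt=\la\psi,v_1\ra .
\end{equation}
\end{lemma}

\begin{proof}
Normalize the data. For $0<p<2$, the mean of $\la y\ra^{-p}$ over the sphere $|y-x|=t$ is
\[
\frac1{2rt}\int_{|t-r|}^{t+r}\la s\ra^{-p}s\,ds\lesssim\la t+r\ra^{-p}.
\]
So Kirchhoff's formula gives the first bound in \eqref{free1}, which implies the second when $r\ge t/2$. For $r\le t/2$ the same formula gives $|\nabla v|\lesssim\la t\ra^{-19/10}$, and we use that $v$ vanishes on the axis.

For \eqref{free2} we integrate $\frac d{dt}\la\psi,\partial_tv\ra=-\la\sigma',v\ra$. The boundary term at infinity vanishes, because $\psi\in L^2$ and $\partial_tv(t)$ tends weakly to zero in $L^2$.
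\end{proof}

\section{The steady state and its linearization}\label{sec.state}

\subsection{Existence and decay: Proof of Proposition~\ref{prop.state}(i)}
We minimize
\[
J(z)=\int\tfrac12|\nabla z|^2+\tfrac12Vz^2+\tfrac16z^6\,dx
\]
over real $z\in\dot H^1$ which are odd in $x_1$ and even in $x_2$. The functional is coercive and weakly lower semicontinuous.

Among the nonzero angular Fourier modes, the first has the smallest centrifugal term. Hence by (V2) the quadratic part of $J$ is negative at some function of the form $x_1a(x_1^2+x_2^2,x_3)$, and $\inf J<0$. Let $\phi\neq0$ be a minimizer. Replacing it by $\operatorname{sgn}(x_1)|\phi|$, we may assume that $\phi\ge0$ for $x_1>0$. By the reflection invariance of $J$, it is a steady state.

Kato's inequality gives $-\Delta|\phi|\le|V\phi|$, so $|\phi|\le E_0|V\phi|\lesssim\la r\ra^{-1}$ and $\phi$ is smooth. The strong maximum principle and Hopf's lemma show that $\phi>0$ for $x_1>0$ and that $\partial_1\phi>0$ on $x_1=0$.

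Now $\sigma=O(\la r\ra^{-5})$ has integral zero, so $\phi=E_0\sigma=O(\la r\ra^{-2})$. Rescaled elliptic estimates give the bounds for the derivatives. Thus $\sigma=O(\la r\ra^{-10})$, and the expansion in (i) holds with $d=\la\sigma,x_1\ra$.

To see that $d>0$, let $\underline\phi=x_1(r^{-3}+r^{-4})$, for which $\Delta\underline\phi=4x_1r^{-6}$. If $R$ is large, then in $\{r>R,\ x_1>0\}$ we have
\[
(-\Delta+\phi^4)\underline\phi\le0=(-\Delta+\phi^4)\phi .
\]
On the boundary $\phi\ge c\underline\phi$ for some $c>0$. By the maximum principle this holds throughout the region, so $d>0$. \qed

\subsection{The zero mode: Proof of Proposition~\ref{prop.state}(ii)}
It suffices to consider real $z$. Suppose that $p>0$ solves $(-\Delta+U)p=0$ in a half space $H$, with $U\in L^{3/2}$ smooth. Then
\begin{equation}\label{gs}
\int_H|\nabla z|^2+Uz^2\,dx\ge\int_Hp^2|\nabla(z/p)|^2\,dx,\qquad z\in\dot H^1_0(H).
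\end{equation}
This is an identity for test functions, and it extends by density and lower semicontinuity. Taking $p=\phi$ and $U=V+\phi^4$, we get
\begin{equation}\label{gs1}
\int_{x_1>0}|\nabla z|^2+Wz^2\,dx\ge4\int_{x_1>0}\phi^4z^2\,dx,\qquad z\in\dot H^1_0(\{x_1>0\}).
\end{equation}

The function $\psi$ solves $(-\Delta+W)\psi=0$, is even in $x_1$, and is odd in $x_2$. It vanishes on $x_2=0$, while on $\{x_1=0,\ x_2>0\}$ it equals $-x_2\partial_1\phi<0$. We may therefore test its equation with $z=\psi_+1_{\{x_1,x_2>0\}}$, and \eqref{gs1} gives $z=0$. By the strong maximum principle, $\psi<0$ for $x_2>0$. So \eqref{gs} also applies in $\{x_2>0\}$, with $p=-\psi$ and $U=W$.

Split an antisymmetric $z$ into its odd and even parts $z_1,z_2$ with respect to $x_1$. They are orthogonal for the quadratic form, and $z_2$ is odd in $x_2$. By \eqref{gs1} the form is positive at $z_1$ unless $z_1=0$. By \eqref{gs} it is positive at $z_2$ unless $z_2/\psi$ is constant. \qed

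\subsection{Two moments of the source}
We shall need the identities
\begin{align}
\frac1{8\pi}\iint|x-y|\,\sigma'(x)\sigma'(y)\,dx\,dy&=-I,\label{mom1}\\
\frac1{24\pi}\iint|x-y|^2\sigma'(x)\sigma'_\alpha(y)\,dx\,dy&=-I\gamma\cos\alpha .\label{mom2}
\end{align}
For the first, $\Phi=\frac1{8\pi}|\cdot|*\sigma'$ satisfies $\Delta\Phi=\psi$. Since $\int\sigma'=0$, we also have $\Phi=O(1)$ and $\nabla\Phi=O(\la r\ra^{-1})$. Hence $\la\sigma',\Phi\ra=-\la\Delta\psi,\Phi\ra=-I$.

In the second, only the term $-2x\cdot y$ contributes. As $\int x\sigma'\,dx=(0,-d,0)$, the left side equals $-d^2\cos\alpha/(12\pi)$.

\section{Local decay estimates}\label{sec.lin}

Here we prove Theorem~\ref{thm.lin}, working in the complexification of $Y$. For $\Re s\ge0$ let $G(s)$ be the operator with kernel $e^{-s\rho}/(4\pi\rho)$, and set
\[
A(s)=1+G(s)W .
\]
The main point is that $\Pi A(s)^{-1}$ is regular at $s=0$, although $A(s)^{-1}$ is not.

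\medskip
{\bf Step 1: Regularity and large $s$.} For $j=0,1,2$ the kernel $\la x\ra^{-5}\rho^{j-1}\la y\ra^{-3}$ is square integrable. Hence $G(s)W$ is Hilbert--Schmidt on $Y$, holomorphic for $\Re s>0$, and bounded and continuous on $\Re s\ge0$ together with its first two derivatives. We also have the free resolvent bound \cite{Agmon}
\[
\|\la x\ra^{-1}G(s)\la x\ra^{-1}\|_{L^2\to L^2}\lesssim|s|^{-1},\qquad\Re s\ge0,\quad|s|\ge1 .
\]
So for large $|s|$ the inverse $A(s)^{-1}$ exists and is bounded, along with two derivatives.

\medskip
{\bf Step 2: Invertibility for $s\neq0$.} By the Fredholm alternative it suffices to prove injectivity. Let $z=-G(s)Wz$ with $z\in Y$. Then $(-\Delta+W)z=-s^2z$.

If $\Re s>0$, then $z\in H^2$ and $-s^2\notin[0,\infty)$. Proposition~\ref{prop.state}(ii) gives $z=0$.

Let $s=i\lambda$ with $\lambda\in\R\setminus\{0\}$, and put $f=Wz$. From $\la r\ra^3f\in L^2$ we get $z=O(\la r\ra^{-1})$, hence $f=O(\la r\ra^{-9})$. So $z$ is outgoing:
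\[
z(x)=-\frac{e^{-i\lambda r}}{4\pi r}\hat f(-\lambda x/r)+O(r^{-2}),\qquad \hat f(\xi)=\int e^{-iy\cdot\xi}f\,dy .
\]
The number $\la G(i\lambda)f,\bar f\ra=-\int W|z|^2$ is real. Its imaginary part is also equal to
\[
-\frac{\lambda}{16\pi^2}\int_{S^2}|\hat f(\lambda e)|^2\,de .
\]
The leading term of $z$ therefore vanishes, and $z\in L^2$. By Kato's theorem \cite{Kato}, a Schr\"odinger operator with a smooth real potential which is $o(r^{-1})$ has no positive eigenvalues. Thus $z=0$.

\medskip
{\bf Step 3: The threshold.} We have
\[
A(s)\psi=(G(0)-G(s))\sigma' .
\]
This is a $C^4$ function of $s$ with values in $Y$, since $\int\rho^3|\sigma'(y)|\,dy\lesssim\la r\ra^3$. It vanishes to second order at $s=0$, because $\int\sigma'=0$. Hence $\Psi(s)=s^{-2}A(s)\psi$ is $C^2$ on $\Re s\ge0$, and by \eqref{mom1},
\[
\Psi(0)=-\frac1{8\pi}|\cdot|*\sigma',\qquad\la\Psi(0),\sigma'\ra=I\ne0 .
\]
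Define
\[
B(s)z=A(s)\Pi z+\la z,\chi\ra\Psi(s).
\]
This is a $C^2$ family of compact perturbations of the identity. For $s\neq0$ we have $B(s)=A(s)\big(\Pi+s^{-2}(1-\Pi)\big)$, and so
\begin{equation}\label{grushin}
\Pi A(s)^{-1}=\Pi B(s)^{-1}.
\end{equation}

We claim that $B(0)$ is invertible. Suppose that $B(0)z=0$. The range of $A(0)$ is orthogonal to $\sigma'=-W\psi$, because $E_0W\psi=-\psi$. Pairing with $\sigma'$ thus gives $\la z,\chi\ra=0$. Then $\Pi z=z$ and $A(0)z=0$. Since $Wz\in L^{6/5}$, it follows that $z\in\dot H^1$ and $(-\Delta+W)z=0$. By Proposition~\ref{prop.state}(ii), $z$ is a multiple of $\psi$. Hence $z=\Pi z=0$.

\medskip
{\bf Step 4: Return to the time variable.} By Steps 1--3 and \eqref{grushin}, $M(s)=\Pi A(s)^{-1}$ is holomorphic for $\Re s>0$, and bounded and continuous on $\Re s\ge0$ together with two derivatives. By the Paley--Wiener theorem, the multiplier $M(\partial_t)$ on $L^2(\R;Y)$ is causal. By Plancherel's theorem,
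\begin{equation}\label{wt}
\|\la t-a\ra^2M(\partial_t)h\|_{L^2(\R;Y)}\lesssim\|\la t-a\ra^2h\|_{L^2(\R;Y)},\qquad a\in\R .
\end{equation}

Given $z$ and $h$ as in the theorem, extend $z$ by zero for $t>t_0$, and extend $h$ as $z+E(Wz)$. Both lie in $L^2(\R;Y)$, and the Fourier transform in time gives $\Pi z=M(\partial_t)h$. By causality, only $h1_{t\le t_0}$ contributes for $t\le t_0$. We cut this function into pieces on unit intervals and apply \eqref{wt} to each. This proves \eqref{lin}. \qed

\section{Pointwise estimates}\label{sec.pt}

\subsection{The modulated equation}
Let $u$ be as in Theorem~\ref{thm.main}, and let $v$ be the free wave with data $(v_0,v_1)=(u_0,u_1-\omega_0\psi)$. Then
\begin{equation}\label{vdata}
\|(v_0,v_1)\|_\cD\lesssim\omega_0,\qquad\la v_1,\psi\ra=0,
\end{equation}
and $u-v$ has data $(\phi,\omega_0\psi)$.

On bounded time intervals $E$ preserves polynomial weights. So a contraction argument for the integral equation shows that $u-v$ is continuous and $O(\la r\ra^{-2})$, locally uniformly in time, for as long as $u$ stays bounded. The solution obtained in this way has finite energy and is locally in $L^5_tL^{10}_x$, so it is the given one.

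Consider the $C^2$ function
\[
Z(t)=\int(u-v)\,\eta\,(x_1+ix_2)\,dx,\qquad Z(0)=1,\quad\dot Z(0)=-i\omega_0 .
\]
While $Z\ne0$ we write $Z=me^{-i\theta}$ with $m>0$ and $\theta(0)=0$, and we set
\[
\omega=\dot\theta,\qquad w=u-v-\phi_\theta .
\]
Then $\omega(0)=\omega_0$, $\dot m(0)=0$ and $\vec w(0)=0$. The same average of $\phi_\theta$ equals $e^{-i\theta}$. Hence
\begin{equation}\label{orth}
\la w,\chi_\theta\ra=0,\qquad m=1+\la w,(x_1\eta)_\theta\ra .\end{equation}

The equation for $w$ is
\begin{equation}\label{weq}
\Box w=-E_0q+g,
\end{equation}
where
\begin{gather*}
q=\dot\omega\,\sigma'_\theta+\omega^2\sigma''_\theta,\qquad g=-W_\theta(v+w)+N,\\
N=-(\phi_\theta+v+w)^5+\phi_\theta^5+5\phi_\theta^4(v+w).
\end{gather*}
For $t<0$ we set $w=q=g=0$, $\omega=\omega_0$ and $\theta=0$. By \eqref{E2box},
\begin{equation}\label{rep}
w=E_2q+Eg .
\end{equation}

We shall assume that on an interval $[0,T]$ the solution is bounded, $Z\ne0$, and
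\begin{equation}\label{boot}
\omega^2\le4\nu(t),\qquad|w|\le K\nu(t-r),\qquad|w|\le K^2\mu(t-r)\la r\ra^{-1}.
\end{equation}

\begin{proposition}\label{prop.pt}
Let $K\ge1$, let $\omega_0$ be small depending on $K$, and assume \eqref{boot}. Then on $[0,T]$ we have $m\ge\frac12$ and
\begin{equation}\label{pt1}
|w|\lesssim\nu(t-r),\qquad|w|\lesssim K\mu(t-r)\la r\ra^{-1},
\end{equation}
with implicit constants independent of $K$ and $T$. In addition,
\begin{equation}\label{pt2}
|\dot\omega|\lesssim K\nu,\quad|\omega|\lesssim K\mu,\quad|g|\lesssim K\nu(t+r)\la r\ra^{-\frac72},\quad|\la\psi_\theta,N\ra|\lesssim_K\nu^2 .
\end{equation}
\end{proposition}

\subsection{Proof of Proposition~\ref{prop.pt}}
In this proof, a constant depends on $K$ only when this is indicated.

\medskip
{\bf Step 1: The source terms.} We have
\[
|N|\lesssim\la r\ra^{-6}(v^2+w^2)+|v|^5+|w|^5 .
\]
By \eqref{boot}, \eqref{free1}, \eqref{w1} and \eqref{w2},
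\begin{align*}
\la r\ra^{-6}v^2&\lesssim\omega_0\nu(t+r)\la r\ra^{-6},&
\la r\ra^{-6}w^2&\lesssim_K\omega_0\nu(t+r)\la r\ra^{-\frac{17}4},\\
|v|^5&\lesssim\omega_0^3\mu(t+r)^2\la r\ra^{-\frac72},&
|w|^5&\lesssim_K\omega_0^3\mu(t+r)^2\la r\ra^{-4}.
\end{align*}
Similarly $|W_\theta v|\lesssim\nu(t+r)\la r\ra^{-7}$ and $|W_\theta w|\lesssim K\nu(t+r)\la r\ra^{-25/4}$. For small $\omega_0$ this gives the bound for $g$ in \eqref{pt2}, and
\begin{equation}\label{g0}
|g+W_\theta w|\lesssim\nu(t+r)\la r\ra^{-\frac72}.
\end{equation}
For the last bound in \eqref{pt2} we estimate instead
\[
\la r\ra^{-2}|N|\lesssim_K\nu(t)^2\la r\ra^{-6}+\big(\nu(t)^2+\mu(t)^5\big)\la r\ra^{-\frac92}+\omega_0^5\la r\ra^{-2}\la t+r\ra^{-\frac92}.
\]
The integral in $x$ is $O_K(\nu^2+\omega_0^5\la t\ra^{-7/2})=O_K(\nu^2)$.

\medskip
{\bf Step 2: The angle.} Since $\partial_t^2(u-v)=\Delta w+g$, the bound \eqref{g0} gives
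\[
|\ddot Z|\lesssim\|w(t)\|_{L^1(r<1)}+\nu(t)\lesssim K\nu(t).
\]
On the other hand,
\[
e^{i\theta}\ddot Z=\ddot m-m\omega^2-i(m\dot\omega+2\dot m\omega).
\]
By \eqref{orth}, $m=1+O(K\nu)$, so $m\ge\frac12$. The real part gives $|\ddot m|\lesssim K\nu$. It follows that $|\dot m|\lesssim K\nu$: we integrate from $0$ if $t\le1$, and interpolate on $[t-1,t]$ otherwise. The imaginary part now gives
\begin{equation}\label{omdot}
|\dot\omega|\lesssim\|w(t)\|_{L^1(r<1)}+\nu(t)\lesssim K\nu(t).
\end{equation}

For $t\le\omega_0^{-1}$, integrating \eqref{omdot} yields $|\omega|\lesssim K\omega_0\lesssim K\mu$. For $t\ge\omega_0^{-1}$ we have $\nu\lesssim\mu^2$, so $|\omega|\lesssim\mu$ by \eqref{boot}. This completes the proof of \eqref{pt2}.

With our conventions for $t<0$, we have $q=\partial_t(\omega\sigma'_\theta)$ on $(-\infty,T]$. Hence $E_2q=E_1(\omega\sigma'_\theta)$ by \eqref{E12}. Applying \eqref{ret3} and \eqref{ret1} to the two terms of \eqref{rep}, we obtain the second bound in \eqref{pt1}.

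\medskip
{\bf Step 3: The local bound.} We claim that
\begin{equation}\label{loc}
\|w\|_{L^2([t_0-1,t_0];Y)}\lesssim\nu(t_0),\qquad 0\le t_0\le T .
\end{equation}
We freeze the angle at $\theta_0=\theta(t_0)$. Let $a(t)$ be the forward solution of $\ddot a=\dot\omega$, and let $z=w+a\psi_{\theta_0}$. By \eqref{E12},
\[
a\psi_{\theta_0}+E(W_{\theta_0}a\psi_{\theta_0})=(E_0-E)(a\sigma'_{\theta_0})=-E_2(\dot\omega\sigma'_{\theta_0}).
\]
Adding this to \eqref{rep} gives $z+E(W_{\theta_0}z)=h$, where
\[
h=E_2(q-\dot\omega\sigma'_{\theta_0})+E\big((W_{\theta_0}-W_\theta)w\big)+E(g+W_\theta w).
\]

For $0\le s\le t_0$, \eqref{pt2} shows that
\[
\min(1,|\theta(s)-\theta_0|)\lesssim(K\omega_0)^{\frac14}\la t_0-s\ra^{\frac14}.
\]
Thus, if $K^5\omega_0\le1$,
\begin{align*}
|(q-\dot\omega\sigma'_{\theta_0})(s,y)|&\lesssim\la t_0-s\ra^{\frac14}\nu(s)\la y\ra^{-10},\\
|(W_{\theta_0}-W_\theta)w(s,y)|&\lesssim\la t_0-s\ra^{\frac14}\nu(s-|y|)\la y\ra^{-8}.
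\end{align*}
We estimate the first term of $h$ by \eqref{ret4}, the second directly from the formula for $E$, and the third by \eqref{g0} and \eqref{ret1}. Using \eqref{w2}, we get
\[
|h(t,x)|\lesssim\la t_0-t\ra^{\frac14}\nu(t)\la r\ra^2,\qquad0\le t\le t_0 .
\]
Since $\la r\ra^{-3}\in L^2$, it follows that $\|h(t)\|_Y\lesssim\la t_0-t\ra^{1/4}\nu(t)$.

Theorem~\ref{thm.lin}, rotated by $\theta_0$, and \eqref{w3} now bound the function
\[
z-\la z,\chi_{\theta_0}\ra\psi_{\theta_0}=w-\la w,\chi_{\theta_0}-\chi_\theta\ra\psi_{\theta_0}
\]
by $O(\nu(t_0))$ in $L^2([t_0-1,t_0];Y)$. Here we used \eqref{orth}. On this interval the last term has norm $O(K^2\omega_0\nu(t_0))$, and \eqref{loc} follows.

\medskip
{\bf Step 4: From local to pointwise bounds.} Let $K_0\le K$ be the supremum of $|w|/\nu(t-r)$ for $t\le T$. By \eqref{omdot} and \eqref{loc}, $\|\dot\omega\|_{L^1[s-1,s]}\lesssim\nu(s)$. So \eqref{ret4} gives $|E_2q|\lesssim\nu(t-r)$. From \eqref{rep}, \eqref{g0} and \eqref{ret1} we obtain
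\[
|w|\lesssim\nu(t-r)+\cT|w|,\qquad\cT f=E(\la r\ra^{-8}f).
\]

Split $\cT=\cT_{in}+\cT_{out}$ by restricting $f$ to $r\le R$ and to $r>R$, where $R\geq1$. By \eqref{w2} and \eqref{ret1}, $\cT$ is bounded for the norm $\sup|f|/\nu(t-r)$, and $\cT_{out}$ has norm $O(R^{-1})$. Iterating once,
\[
|w|\lesssim(1+K_0R^{-1})\nu(t-r)+\cT_{in}^2|w| .
\]
The value of $\cT_{in}^2|w|$ at $(t,x)$ involves only the values of $w$ in
\[
S=\{(s,y):\ |y|\le R,\ \ t-r-3R\le s\le\min(t,t-r+R)\}.
\]
The kernel of $E$ is positive, and that of $E^2$ is $\frac1{8\pi}1_{\{t>|x|\}}$. Therefore, by \eqref{loc},
\[
\cT_{in}^2|w|(t,x)\le\frac1{8\pi}\|w\|_{L^1(S)}\lesssim_R\nu(t-r).
\]
Hence $K_0\le C(1+K_0R^{-1})+C_R$. Taking $R=2C$ gives the first bound in \eqref{pt1}. \qed

\section{The spin-down law}

We now fix $K$ so large that \eqref{pt1} improves the last two bounds in \eqref{boot} by a factor of two. From here on, constants may depend on $K$.

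\subsection{The angular momentum balance}
\begin{proposition}\label{prop.bal}
Assume \eqref{boot}, with $\omega_0$ small. There is $\ell\in C^1[0,T]$ with $\ell(0)=\omega_0$ and $|\ell-\omega|\lesssim\nu$, so that
\begin{equation}\label{bal}
\dot\ell=-\gamma\omega^3+I^{-1}\la\sigma'_\theta,v\ra+O(\nu^2).
\end{equation}
\end{proposition}

\begin{proof}
Since $\sigma'_\theta=-W_\theta\psi_\theta$ and $\psi_\theta=E_0\sigma'_\theta$, the definition of $g$ gives
\[
\la\sigma'_\theta,w\ra=\la\sigma'_\theta,E_0g\ra-\la\sigma'_\theta,v\ra-\la\psi_\theta,N\ra .
\]
Inserting \eqref{rep} and using \eqref{pt2}, we obtain
\begin{equation}\label{bal0}
\la\sigma'_\theta,E_2q\ra+\la\sigma'_\theta,(E-E_0)g\ra=-\la\sigma'_\theta,v\ra+O(\nu^2).
\end{equation}

We begin with the second term on the left. By \eqref{E12} it equals
\[
\dot b+\la\dot\omega\sigma''_\theta+\omega^2\sigma'''_\theta,E_2g\ra,\qquad
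b=\la\sigma'_\theta,E_1g\ra-\omega\la\sigma''_\theta,E_2g\ra .
\]
Here $b(0)=0$. By \eqref{ret2}, \eqref{boot} and \eqref{pt2}, we have $|b|\lesssim\nu$ and
\begin{equation}\label{bal1}
\la\sigma'_\theta,(E-E_0)g\ra=\dot b+O(\nu^2).
\end{equation}

For the first term we introduce
\[
k(\tau,\alpha)=\frac1{4\pi}\iint\Big(1-\frac\tau\rho\Big)_+\sigma'(x)\sigma'_\alpha(y)\,dx\,dy,\qquad\tau\ge0 .
\]
Exchanging $x$ and $y$ and rotating shows that $k$ is even in $\alpha$. The integrand vanishes unless $\max(|x|,|y|)\ge\tau/2$, so $|\partial_\alpha^jk|\lesssim_j\la\tau\ra^{-7}$. By \eqref{mom1} and \eqref{mom2},
\begin{equation}\label{kmom}
\int_0^\infty k(\tau,0)\,d\tau=-I,\qquad\int_0^\infty\tau\,\partial_\alpha^2k(\tau,0)\,d\tau=I\gamma .
\end{equation}
With $\delta=\theta(t-\tau)-\theta(t)$, rotation invariance gives
\[
\la\sigma'_\theta,E_2q\ra=\int_0^t\dot\omega(t-\tau)k(\tau,\delta)+\omega(t-\tau)^2\partial_\alpha k(\tau,\delta)\,d\tau .
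\]

Write $\tilde\nu=\nu(t-\tau)$. On $[t-\tau,t]$ we have $\omega^2+|\dot\omega|\lesssim\tilde\nu$. Hence
\[
\delta^2\lesssim\tau^2\tilde\nu,\qquad|\omega(t-\tau)-\omega(t)|\lesssim\tau\tilde\nu,\qquad|\delta+\tau\omega(t)|\lesssim\tau^2\tilde\nu .
\]
We expand at $\alpha=0$, where $\partial_\alpha k=0$. The integrand becomes
\[
\dot\omega(t-\tau)k(\tau,0)-\omega(t)^3\,\tau\,\partial_\alpha^2k(\tau,0)+O(\la\tau\ra^{-5}\tilde\nu^2).
\]
By \eqref{w2} the error is $O(\la\tau\ra^{-3/2}\nu(t)^2)$, which is integrable in $\tau$. Extending the integral of the middle term to $[0,\infty)$ costs $O(\omega_0^3\la t\ra^{-5})=O(\nu^2)$. By \eqref{kmom} we conclude that
\begin{equation}\label{bal2}
\la\sigma'_\theta,E_2q\ra=-I\dot\ell_0-I\gamma\omega^3+O(\nu^2),\qquad
\ell_0(t)=-\frac1I\int_0^\infty\omega(t-\tau)k(\tau,0)\,d\tau .
\end{equation}
Moreover $\ell_0(0)=\omega_0$, and
\[
|\ell_0-\omega|\lesssim\int_0^\infty\tau\tilde\nu\la\tau\ra^{-7}d\tau\lesssim\nu .
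\]
The proposition follows from \eqref{bal0}, \eqref{bal1} and \eqref{bal2}, with $\ell=\ell_0-b/I$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm.main}}
Assume \eqref{boot} on $[0,T]$, and let $T_1=\omega_0^{-1/4}$.

\medskip
{\bf Step 1: The transient.} For $t\le T_1$ we have $\omega^2\lesssim\omega_0^2$ by \eqref{pt2}, whereas $\nu\gtrsim\omega_0^{23/16}$. So $\omega^2\le\nu$ there if $\omega_0$ is small.

Suppose that $T\ge T_1$. By \eqref{free1} and $|\theta(t)|\lesssim\omega_0t$,
\begin{equation}\label{torque}
|\la\sigma'_\theta,v\ra|\lesssim\omega_0\la t\ra^{-\frac{19}{10}},\qquad
|\la\sigma'_\theta-\sigma',v\ra|\lesssim\omega_0^2\la t\ra^{-\frac9{10}}.
\end{equation}
By \eqref{free2} and \eqref{vdata}, $\int_0^\infty\la\sigma',v\ra\,dt=0$. Also $\int_0^\infty\nu^2dt\lesssim\omega_0^2$. Integrating \eqref{bal} we obtain
\begin{equation}\label{T1}
\begin{split}
\ell(T_1)&=\omega_0+O\big(\omega_0^3T_1+\omega_0T_1^{-\frac9{10}}+\omega_0^2T_1^{\frac1{10}}+\omega_0^2\big)\\
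&=\omega_0\big(1+O(\omega_0^{\frac15})\big).
\end{split}
\end{equation}

\medskip
{\bf Step 2: Later times.} For $t\ge T_1$, \eqref{w1} gives $\mu\gtrsim\omega_0t^{-1/2}\ge t^{-9/2}$. Hence
\[
\nu\lesssim\mu^2+\mu t^{-\frac54}\lesssim\mu^{\frac65},\qquad\nu^2\lesssim\mu^4+\omega_0t^{-\frac{19}{10}}.
\]
As long as $\mu/2\le\ell\le2\mu$, we thus have $\omega=\ell(1+O(\mu^{1/5}))$. By \eqref{bal} and \eqref{torque},
\[
\frac d{dt}\big(\ell^{-2}-\mu^{-2}\big)=O\big(\mu^{\frac15}+\omega_0\mu^{-3}t^{-\frac{19}{10}}\big).
\]
We integrate from $T_1$, using \eqref{T1}, $\frac d{dt}\mu^{-9/5}=\frac95\gamma\mu^{1/5}$ and $\mu^{-3}\lesssim\omega_0^{-3}+t^{3/2}$. The result is
\[
|\ell^{-2}-\mu^{-2}|\lesssim\omega_0^{-\frac95}+\mu^{-\frac95}+t^{\frac35}\lesssim\mu^{-\frac95}.
\]
So $\ell=\mu(1+O(\mu^{1/5}))$. For small $\omega_0$, continuity shows that this holds on all of $[T_1,T]$. This proves \eqref{law} on that interval, and with Step 1 it gives $\omega^2\le2\nu$ on $[0,T]$.

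\medskip
{\bf Step 3: Continuation.} The bounds \eqref{boot} hold strictly at $t=0$. The best constants in them depend continuously on $T$, because $w$ is continuous and $O(\la r\ra^{-2})$. We have improved all three bounds, and they keep $u$ bounded and $|Z|\ge\frac12$. Hence \eqref{boot} holds for all $T$, and \eqref{law} holds for all $t\ge T_1$.

\medskip
{\bf Step 4: The radiation.} By \eqref{weq} and \eqref{pt2},
\[
|\Box w|\lesssim\nu(t)\la r\ra^{-2}\lesssim\la t\ra^{-1}\la r\ra^{-2}.
\]
The part of $\Box w$ in $\{r>\la t\ra\}$ has $L^2_x$ norm $O(\la t\ra^{-3/2})$, so it lies in $L^1_tL^2_x$. The remaining part, multiplied by $\la r\ra^{3/4}$, has $L^2_x$ norm $O(\la t\ra^{-3/4})$, so it lies in $\la r\ra^{-3/4}L^2_{t,x}$.

Free waves $f$ obey the local energy estimate (see for instance \cite{MS})
\[
\|\la r\ra^{-\frac34}\nabla_{t,x}f\|_{L^2_{t,x}}\lesssim\|\vec f(0)\|_{\dot H^1\times L^2}.
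\]
Let $\mathcal U(t)$ be the free wave group. By duality, the integral $\int_0^\infty\mathcal U(-t)(0,\Box w(t))\,dt$ converges in $\dot H^1\times L^2$. So $\vec w-\vec w_L\to0$ for some free wave $w_L$. Since $\|\partial_t\phi_\theta\|_{L^2}=I^{1/2}|\omega|\to0$, we obtain \eqref{resolution} with $u_L=v+w_L$.

Finally, integrating \eqref{law} gives $\theta(t)\sim(2t/\gamma)^{1/2}$. Free waves tend weakly to zero, so the weak limit points of $u(t)$ are exactly the functions $\phi_\theta$. As $\phi_\pi=-\phi\neq\phi$, the limit \eqref{scatter} fails for every choice of $Q$ and $u_L$. \qed

\subsection{Proof of Corollary~\ref{cor}}
For a), take $\Lambda=I\|(u_0,u_1)\|_\cD/|\la u_1,\psi\ra|$ in Theorem~\ref{thm.main}, and reflect in $x_2$ if $\varepsilon\la u_1,\psi\ra<0$.

For b), note that $(\phi,0)\in\cD$ and that $\omega_0$ is a continuous functional on $\cD$. So the conditions $0<\omega_0<\omega_*$ and $\|(u_0,u_1)\|_\cD<\Lambda\omega_0$ define an open set of data. Let $\zeta\in C_0^\infty$ be radial and equal to $1$ near the origin, and consider
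\[
\vec u(0)=\zeta(\varepsilon x)\,(\phi,\varepsilon\psi).
\]
As $\varepsilon\to0^+$ we have $\|(u_0,u_1)\|_\cD\lesssim\varepsilon^{11/10}+\varepsilon$ and $\omega_0/\varepsilon\to1$. If $\Lambda$ is fixed large enough, these data belong to the open set for all small $\varepsilon$. \qed

\begin{thebibliography}{99}

\bibitem{Agmon} S. Agmon, \emph{Spectral properties of Schr\"odinger operators and scattering theory}, Ann. Scuola Norm. Sup. Pisa (4) 2 (1975), 151--218.

\bibitem{BG} M. Beceanu and M. Goldberg, \emph{Strichartz estimates and maximal operators for the wave equation in $\R^3$}, J. Funct. Anal. 266 (2014), 1476--1510.

\bibitem{CHS3} X. Chen, J. Holmer and S. Shen, \emph{A counterexample to fixed-profile soliton resolution for the three-dimensional quintic wave equation}, arXiv:2611.17291.

\bibitem{CHS5} X. Chen, J. Holmer and S. Shen, \emph{Radiation and persistent shape dynamics for the five-dimensional energy-critical nonlinear wave equation}, arXiv:2611.17243.

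\bibitem{DJKM} T. Duyckaerts, H. Jia, C. Kenig and F. Merle, \emph{Soliton resolution along a sequence of times for the focusing energy critical wave equation}, Geom. Funct. Anal. 27 (2017), 798--862.

\bibitem{DKM} T. Duyckaerts, C. Kenig and F. Merle, \emph{Classification of radial solutions of the focusing, energy-critical wave equation}, Camb. J. Math. 1 (2013), 75--144.

\bibitem{HJ} A. Haraux and M. A. Jendoubi, \emph{Convergence of bounded weak solutions of the wave equation with dissipation and analytic nonlinearity}, Calc. Var. Partial Differential Equations 9 (1999), 95--124.

\bibitem{JK} A. Jensen and T. Kato, \emph{Spectral properties of Schr\"odinger operators and time-decay of the wave functions}, Duke Math. J. 46 (1979), 583--611.

\bibitem{JLSX1} H. Jia, B. Liu, W. Schlag and G. Xu, \emph{Generic and non-generic behavior of solutions to the defocusing energy critical wave equation with potential in the radial case}, arXiv:1506.04763.

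\bibitem{JLSX2} H. Jia, B. Liu, W. Schlag and G. Xu, \emph{Global center stable manifold for the defocusing energy critical wave equation with potential}, arXiv:1706.09284.

\bibitem{JLX} H. Jia, B. Liu and G. Xu, \emph{Long time dynamics of defocusing energy critical $3+1$ dimensional wave equation with potential in the radial case}, Comm. Math. Phys. 339 (2015), 353--384.

\bibitem{John} F. John, \emph{Blow-up of solutions of nonlinear wave equations in three space dimensions}, Manuscripta Math. 28 (1979), 235--268.

\bibitem{Kato} T. Kato, \emph{Growth properties of solutions of the reduced wave equation with a variable coefficient}, Comm. Pure Appl. Math. 12 (1959), 403--425.

\bibitem{KS} M. Kunze and H. Spohn, \emph{Radiation reaction and center manifolds}, SIAM J. Math. Anal. 32 (2000), 30--53.

\bibitem{MMT} J. Marzuola, J. Metcalfe and D. Tataru, \emph{Strichartz estimates and local smoothing estimates for asymptotically flat Schr\"odinger equations}, J. Funct. Anal. 255 (2008), 1497--1553.

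\bibitem{MS} J. Metcalfe and C. D. Sogge, \emph{Long-time existence of quasilinear wave equations exterior to star-shaped obstacles via energy methods}, SIAM J. Math. Anal. 38 (2006), 188--209.

\bibitem{OG} J. P. Ostriker and J. E. Gunn, \emph{On the nature of pulsars. I. Theory}, Astrophys. J. 157 (1969), 1395--1417.

\bibitem{SW} A. Soffer and M. I. Weinstein, \emph{Resonances, radiation damping and instability in Hamiltonian nonlinear wave equations}, Invent. Math. 136 (1999), 9--74.

\end{thebibliography}

\end{document}
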